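\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hbr}{h_{\mathrm{br}}}
\newcommand{\hrob}{h_{\mathrm{rob}}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Robust entropy and periodic orbits]{Robust entropy and periodic orbits of nonwandering surface homeomorphisms}
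\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Topological entropy, Nielsen--Thurston theory, braid types, closing lemma}

\begin{document}

\begin{abstract}
Let $g$ be an orientation-preserving homeomorphism of a closed surface. Each finite invariant set of $g$ determines a mapping class, and the supremum of the entropies of these classes is the braid entropy of $g$. We prove that if $g$ is nonwandering, in particular if it preserves area, then its braid entropy is exactly the entropy that survives small $C^0$ perturbations. Moreover, $g$ is a uniform limit of $C^\infty$ diffeomorphisms with any prescribed entropy above this value. The proof rests on two theorems that require no recurrence. First, the entropies of the mapping classes carried by a homeomorphism are dense in an interval. Second, a class relative to a sufficiently dense invariant set has a smooth entropy-minimizing representative close to the given map.
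\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented surface, of any genus. All homeomorphisms of $M$ in this paper preserve the orientation, and they are compared in the uniform distance. Given a homeomorphism $g$ and a finite invariant set $P$, put
\[
 h(g,P)=\inf\{\htop(g'):\ g'\text{ is isotopic to }g\text{ relative to }P\}.
\]
This number can only grow when $P$ is enlarged. The Nielsen--Thurston classification \cite{Thu,FLP} computes it from the stretch factors of the pseudo-Anosov pieces of the class. It is also the exponential growth rate of the number of essential Nielsen classes of the iterates of $g$ in $M\setminus P$ \cite{Jia}.

How much of the entropy of $g$ does Nielsen theory detect? Carrasco, F.~Rodriguez-Hertz, J.~Rodriguez-Hertz and Ures \cite{CRRU} studied this question in pseudo-Anosov isotopy classes. They proved that, for a $C^\infty$ diffeomorphism, the nonempty Nielsen classes in the closed surface account for all the entropy only when that entropy is minimal in the isotopy class. They also asked what remains of their results for homeomorphisms. We take up the underlying question for homeomorphisms in arbitrary isotopy classes, allowing the surface to be punctured along periodic orbits.

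\begin{definition}
The \emph{braid entropy} and the \emph{robust entropy} of $g$ are
\[
 \hbr(g)=\sup_P h(g,P),
 \qquad
 \hrob(g)=\lim_{\epsilon\to0}\ \inf_{d(g',g)<\epsilon}\htop(g').
\]
Here $P$ runs over the finite invariant sets of $g$, including the empty set, and $g'$ runs over homeomorphisms.
\end{definition}

The first quantity depends only on the periodic orbits of $g$. The second is the largest lower semicontinuous function below $\htop$. They satisfy
\begin{equation}\label{eq:basic}
 \hbr(g)\le \hrob(g)\le\htop(g);
\end{equation}
see Proposition~\ref{prop:lsc}. For $C^{1+\alpha}$ diffeomorphisms the three numbers coincide. This is a theorem of Alves and Meiwes \cite[Theorem~B.1]{AM}, based on Katok's horseshoes \cite{Kat} and an argument of Franks and Handel \cite{FH}; the case of Smale's horseshoe is due to Hall \cite{Hal94}. Without differentiability, entropy need not produce periodic points at all: Rees \cite{Ree} constructed a minimal homeomorphism of the torus with positive entropy (see also \cite{BCL}).

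Our main theorem identifies what periodic orbits do measure. Recall that $g$ is \emph{nonwandering} if every nonempty open set meets one of its forward iterates. This includes all area-preserving homeomorphisms.

\begin{theorem}[Entropy formula]\label{thm:main}
If $g$ is a nonwandering homeomorphism of $M$, then
\[
 \hrob(g)=\hbr(g).
\]
Moreover, for every real number $t>\hbr(g)$, the map $g$ is a uniform limit of $C^\infty$ diffeomorphisms with topological entropy $t$.
\end{theorem}

Thus pseudo-Anosov braiding of periodic orbits is the only obstruction to lowering the entropy by a small perturbation, and the obstruction is numerically sharp. The entropy of $g$ may be infinite, and nothing is assumed about its periodic set. The first consequence below is a $C^0$ form of Katok's theorem on the growth of periodic points.

\begin{corollary}\label{cor:main}
Let $g$ be a nonwandering homeomorphism of $M$.
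\begin{enumerate}
\item If every $C^\infty$ diffeomorphism in some $C^0$ neighborhood of $g$ has entropy at least $t>0$, then $\limsup_n\frac1n\log\#\operatorname{Fix}(g^n)\ge t$.
\item Topological entropy is lower semicontinuous at $g$ if and only if $\htop(g)=\hbr(g)$.
\item There are $C^\infty$ diffeomorphisms $g_j\to g$ with $\htop(g_j)\to\htop(g)$.
\end{enumerate}
\end{corollary}

The next two theorems hold for all homeomorphisms. The first says that one braid forces braids of nearly every smaller entropy that the isotopy class allows.

\begin{theorem}[Intermediate values]\label{thm:ivt}
Let $Q$ be a finite invariant set of a homeomorphism $g$, possibly empty. The numbers $h(g,P)$, where $P\supset Q$ is finite and invariant, are dense in $[h(g,Q),\hbr(g)]$.
\end{theorem}

The second localizes the existence of entropy-minimizing representatives.

\begin{theorem}[Controlled representatives]\label{thm:controlled}
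Let $P$ be a finite invariant set of a homeomorphism $g$. Suppose that $P$ contains the vertices of a triangulation of $M$ whose triangles, and their images under $g$, have diameter less than $\epsilon$. Then there is a $C^\infty$ diffeomorphism $\phi$, isotopic to $g$ relative to $P$, such that
\[
 d(\phi,g)<2\epsilon,\qquad \htop(\phi)=h(g,P).
\]
Some positive iterate of $\phi$ is the identity near $P$.
\end{theorem}

To apply this theorem one has to close orbits. In the $C^0$ topology this is easy, but the resulting braids can have very large entropy. Theorem~\ref{thm:ivt} allows us to close orbits at almost no cost.

\begin{theorem}[Closing lemma with entropy control]\label{thm:closing}
Let $g$ be nonwandering, let $A_1,\dots,A_m$ be nonempty open sets, and let $\epsilon>0$. There are a homeomorphism $G$ with $d(G,g)<\epsilon$ and a finite $G$-invariant set $P$ meeting every $A_j$ such that
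\[
 h(G,P)\le\hbr(g)+\epsilon .
\]
\end{theorem}

The idea is to close an orbit arbitrarily, and then to select a finite invariant set of the perturbed map whose entropy is only slightly larger than $\hbr(g)$. That set must pass through the support of the perturbation, and this forces it to visit the prescribed open sets. This is the only use of the nonwandering hypothesis. We do not know whether Theorem~\ref{thm:main} holds without it.

The work of Nitecki \cite{Nit} in the $C^0$ topology, and the recent results on braid stability in symplectic dynamics \cite{AM,Hut,AMS}, give lower bounds for the entropy of perturbed maps. The new part of Theorem~\ref{thm:main} is the matching upper bound. Collins \cite{Col} constructed models of nearly minimal entropy relative to a fixed homoclinic tangle. Garc\'ia-Sassi and Tal \cite{GT} construct conservative models for relative pseudo-Anosov classes as monotone factors. Theorem~\ref{thm:ivt} is in the spirit of the pruning theory of de Carvalho and Hall \cite{dCH}, although its proof uses ergodic theory in place of pruning isotopies.

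The paper is organized as follows. Section~\ref{sec:standard} recalls the Nielsen--Thurston form and describes the effect of adding or forgetting punctures. Section~\ref{sec:horseshoes} studies horseshoes whose corners contain punctures. We show that every ergodic measure of positive entropy in a pseudo-Anosov piece provides such a horseshoe, and that its periodic orbits can be added to the punctures without changing the entropy.

Section~\ref{sec:controlled} proves Theorem~\ref{thm:controlled} by straightening a triangulation and its image in a nonpositively curved metric. Section~\ref{sec:ivt} proves Theorem~\ref{thm:ivt}: the upper endpoint of a gap in the set of entropies would be attained, and it could then be lowered slightly. Section~\ref{sec:formula} proves Theorems~\ref{thm:closing} and~\ref{thm:main}. Section~\ref{sec:questions} lists some open questions.

\section{Standard forms and their periodic orbits}\label{sec:standard}

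\subsection{Standard forms}

Let $P$ be a nonempty finite invariant set of $g$ with $\chi(M\setminus P)<0$. By the Nielsen--Thurston theorem, $g$ is isotopic relative to $P$ to a homeomorphism $\phi$ of the following kind, which we call a \emph{standard form} of $(g,P)$.

The surface is cut into compact \emph{pieces} and \emph{necks}, and $\phi$ permutes each family. A neck is an annulus around a reducing curve or a disk around a point of $P$. The interior of a piece $S$ is a closed Euclidean cone surface $\widehat S$ with finitely many points removed. These points are the \emph{ends} of $S$, and the boundary circles of $S$ are the circles of directions at the ends. Each cycle of pieces is of one of two types.
\begin{itemize}
\item \emph{Pseudo-Anosov.} The changes of flat charts have linear part $\pm\mathrm{Id}$, and $\phi$ has linear part $\pm\operatorname{diag}(\lambda,\lambda^{-1})$ with $\lambda>1$. The cone angles are $k\pi$, with $k\ge3$ at interior cone points and $k\ge1$ at ends, which are then called \emph{$k$-pronged}. The \emph{entropy} of these pieces is $\log\lambda$.
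\item \emph{Periodic.} There are no interior cone points, $\phi$ is an isometry of finite order, and the entropy is $0$.
\end{itemize}
The metric on a periodic piece is obtained from the canonical ideal cell decomposition of an invariant cusped hyperbolic metric \cite{EP}, by making each cell a regular Euclidean polygon with unit sides. Nothing is required of $\phi$ inside the necks.

Write $i_P$ for the geometric intersection number in $M\setminus P$. We use the following classical facts; see \cite{FLP,CB,Boy94}, and \cite{MM} for the last one.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $h(g,P)$ is the largest entropy of a piece. In particular $h(g^n,P)=n\,h(g,P)$ for $n\geq1$.
\item\label{P2} If $c,c'$ are closed curves, or arcs with endpoints in $P$, then $i_P(g^nc,c')$ has exponential growth rate at most $h(g,P)$. If $c$ is an essential nonperipheral simple closed curve in a pseudo-Anosov piece preserved by $\phi^k$, then $\frac1{kn}\log i_P(g^{kn}c,c)$ tends to the entropy of the piece.
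\item\label{P3} Suppose that a fixed point $z\in P$ is a one-pronged end of a pseudo-Anosov piece. Identify the universal cover of $M\setminus P$ with $\mathbb H^2$, and let $\wt z$ be a cusp over $z$. The homeomorphism induced by $g$ on the circle $(\partial\mathbb H^2\setminus\{\wt z\})/\operatorname{Stab}(\wt z)$ has exactly two fixed points, one attracting and one repelling.
\item\label{P4} Suppose that a simple closed curve $c$ cannot be isotoped off a pseudo-Anosov piece $S=\phi^k(S)$. For large $n$, every simple closed curve disjoint from $c$ and $g^{kn}c$ can be isotoped off $S$.
\end{enumerate}
Facts \ref{P1} and \ref{P2} also hold for $P=\emptyset$, with Anosov maps of the torus counted as pseudo-Anosov. On the sphere, $h(g,P)=0$ when $\#P\le3$.

\subsection{Geodesics}\label{subsec:geodesics}

In the universal cover of $M\setminus P$, collapse each component of the preimage of a neck to a point, called a \emph{vertex}. The vertices coming from disks are the cusps. The resulting space $\cY$ is a simply connected piecewise Euclidean complex with finitely many shapes. The link of a vertex consists of one or two lines, and all other links are circles of length at least $2\pi$. Hence $\cY$ is CAT(0) \cite[Chapter~II.5]{BH}. Any two points are joined by a unique geodesic, and two geodesics have connected intersection.

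A path is geodesic if and only if it is piecewise straight and makes angles at least $\pi$ at its corners. Affine maps preserve this condition. Therefore \emph{lifts of $\phi$ send geodesics of $\cY$ to geodesics}.

\subsection{Adding punctures}

A periodic point of $\phi$, of least period $n$, is \emph{rigid} if it lies in the interior of a piece and is isolated in $\operatorname{Fix}(\phi^n)$. The rigid points are the interior periodic points of the pseudo-Anosov pieces and the branch points of the periodic pieces. Their indices are nonzero.

If $R$ is a finite invariant set of rigid points, blowing up $R$ gives a standard form relative to $P\cup R$. It has the same pieces, with additional ends, so
\begin{equation}\label{eq:add}
 h(\phi,P\cup R)=h(\phi,P).
\end{equation}
The next lemma is a form of the isotopy stability theorem of Asimov--Franks and Hall \cite{AF,Hal91,Boy99}. We include the proof for punctured surfaces.

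\begin{lemma}\label{lem:persist}
Let $\phi$ be a standard form of $(g,P)$ and $R$ a finite invariant set of rigid points.
\begin{enumerate}
\item There is a homeomorphism $\xi$, isotopic to the identity relative to $P$, such that $\xi(R)$ is $g$-invariant and $g$ is isotopic to $\xi\phi\xi^{-1}$ relative to $P\cup\xi(R)$.
\item If $R$ lies in the pseudo-Anosov pieces, distinct points of $\xi(R)\cap\operatorname{Fix}(g^n)$ are not Nielsen equivalent for $g^n$ in $M\setminus P$.
\item For fixed $R$, the distance from $\xi(R)$ to $P$ has a positive lower bound valid for all maps near $g$ in its isotopy class relative to $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be an isolated fixed point of $\phi^n$ in the interior of a piece, and let $F_0$ be a lift of $\phi^n$ fixing a lift $\wt z$. Then $\wt z$ is the only fixed point of $F_0$ in $\cY$. Indeed, the geodesic from $\wt z$ to another fixed point would be invariant, and its first straight segment would be fixed pointwise. In particular, $F_0$ fixes no cusp and commutes with no nontrivial deck transformation.

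On the other hand, suppose that $x\notin P$ is a fixed point of $g^n$ very close to $p\in P$. A short arc from $x$ to $p$ and its image lie in a disk containing no other point of $P$. Thus a lift of $g^n$ that fixes a lift of $x$ also fixes a cusp. The required closeness is locally uniform in $g$. These two observations show that (1) implies (2) and (3).

For (1), we may add the orbits one at a time. Let $R$ be the orbit of $z$, of least period $n$. Let $g_t$ be an isotopy from $\phi$ to $g$ relative to $P$, and let $F_t$ be the lifts of $g_t^n$ starting at $F_0$. The set $\mathcal K=\{(\wt x,t):F_t\wt x=\wt x\}$ projects homeomorphically onto an open and closed subset of $\{(x,t):x\notin P,\ g_t^nx=x\}$. This projection stays away from $P$, so $\mathcal K$ is compact. Since the index of $\wt z$ is nonzero, homotopy invariance of the index implies that the component of $(\wt z,0)$ in $\mathcal K$ reaches $t=1$.

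Every point of $\mathcal K$ projects to a point of least period $n$. Otherwise some $F_t$ would be a power of a lift of $g_t^m$, with $m$ a proper divisor of $n$. The same would hold at $t=0$, and that lift of $\phi^m$ would fix the unique fixed point $\wt z$ of $F_0$.

Consider the class of $g_t$ relative to the union of $P$ and the orbit of $x$, up to conjugacy by homeomorphisms isotopic to the identity relative to $P$. It is locally constant on $\mathcal K$, because nearby homeomorphisms that agree on a finite set are isotopic relative to that set. This proves (1).
\end{proof}

\subsection{Forgetting punctures}

Let $Q\subset P$ be invariant. An end of a piece $S$ is \emph{$Q$-free} if its boundary circle bounds, on the side opposite to $S$, a disk disjoint from $Q$. The role of one-prongs in the following criterion is well known in forcing theory \cite{Boy94}.

\begin{lemma}\label{lem:forget}
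Suppose that $h(g,P)>0$. Then $h(g,Q)=h(g,P)$ if and only if some piece of entropy $h(g,P)$ has no $Q$-free one-pronged end.
\end{lemma}

\begin{proof}
For a piece $S$ of period $k=k_S$, let $\phi_S\colon\widehat S\to\widehat S$ be induced by $\phi^k$, and let $E_S$ be the set of ends that are not $Q$-free. We claim that
\begin{equation}\label{eq:forget}
 h(g,Q)=\max_S\, h(\phi_S,E_S)/k_S .
\end{equation}
Both sides vanish if $M$ is the sphere and $Q=\emptyset$. Otherwise, attach to each $S$ the disks of its $Q$-free ends. If the result is a disk, the term of $S$ vanishes. The other surfaces so obtained are incompressible in $M\setminus Q$, and together with annuli and once-punctured disks they form an invariant decomposition of it. By Alexander's trick, their return maps are isotopic to the maps $\phi_S$ on $\widehat S\setminus E_S$. Now \eqref{eq:forget} follows from \ref{P1}.

Let $S$ be pseudo-Anosov, of entropy $\log\lambda$. If $E_S$ contains all its one-pronged ends, then $\phi_S$ is pseudo-Anosov relative to $E_S$, and $h(\phi_S,E_S)=k\log\lambda$.

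Otherwise, the quadratic differential $q$ that defines the flat structure has a pole outside $E_S$. The map $\phi_S$ is $\lambda^{2k}$-quasiconformal, with Beltrami coefficient a positive multiple of $\bar q/|q|$. By Teichm\"uller's theorem, an extremal map relative to $E_S$ is conformal or is associated with a differential having no pole outside $E_S$. So $\phi_S$ is not extremal, and its class contains a $K$-quasiconformal self-map of $\widehat S$ with $K<\lambda^{2k}$. The inequality $i(c,c')^2\le\operatorname{Ext}(c)\operatorname{Ext}(c')$ for extremal lengths and \ref{P2} give
\[
 h(\phi_S,E_S)\le\tfrac12\log K<k\log\lambda .\qedhere
\]
\end{proof}

\section{Pinned horseshoes}\label{sec:horseshoes}

Throughout this section $\phi$ is a standard form relative to $P$. The finite invariant sets under consideration need not contain $P$.

\subsection{Corners}

\begin{definition}
A \emph{flat horseshoe} of period $n$ with $K$ branches consists of an open rectangle $\Pi=I_0\times J_0$ in a flat chart of a pseudo-Anosov piece, compact intervals $I\subset I_0$ and $J\subset J_0$, and open intervals $I_i,J_i$, $1\le i\le K$, such that:
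\begin{itemize}
\item the closures of $I_1,\dots,I_K$ are disjoint and lie in the interior of $I$, and likewise for $J_1,\dots,J_K$ and $J$;
\item $\Psi=\phi^n$ maps $V_i=I_i\times J_0$ affinely onto $H_i=I_0\times J_i$.
\end{itemize}
The \emph{corners} of the $i$th branch are the four components of the open set
\[
 \{z\in V_i:\ z\notin I_0\times J,\ \Psi z\notin I\times J_0\}.
\]
A set \emph{pins} the horseshoe if it meets all $4K$ corners.
\end{definition}

Let $\Lambda$ be the set of points whose $\Psi$-orbit stays in $\bigcup_iV_i$. Each bi-infinite word is the itinerary of exactly one point of $\Lambda$. Punctures at the corners of a horseshoe are used to bound entropy from below in \cite{Mei}; see also \cite{FH,AM}. Part (1) of the next lemma is a bound of this kind. Part (2) will give upper bounds.

\begin{lemma}\label{lem:pinned}
Suppose that a finite $\phi$-invariant set $R$ pins a flat horseshoe.
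\begin{enumerate}
\item $h(\phi,R)\ge\frac1n\log K$.
\item If $R'$ is a finite union of $\phi$-orbits of periodic points of $\Lambda$, then $h(\phi,R\cup R')=h(\phi,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $V_i\setminus\Psi^{-1}(I\times J_0)$ consists of two vertical strips. In each of them, join a point of $R$ below $I_0\times J$ to a point of $R$ above it, by a graph over the vertical coordinate whose interior misses $R\cup R'$. Call these $2K$ disjoint arcs \emph{posts}. They lie in $I\times J_0$, and each crosses every horizontal line with height in $J$ exactly once. The images of the two posts of a branch lie on opposite sides of $I\times J_0$, so they are disjoint from all the posts.

(1) In the universal cover of $M\setminus R$, lifts of posts are lines joining cusps. A \emph{gate} is a pair of lifts of the two posts of one branch, joined by a lift of a horizontal segment that has height in $J$ and misses $R$. The image of this segment is horizontal, has height in $J$, and crosses each post once. Hence the two lines of the image of a gate are separated by $K$ consecutive gates, with which they share no endpoint.

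By induction, the two lines of its $m$th image are separated by $K^m$ gates. Let $c$ be the projection of a line joining an endpoint of one line of the original gate to an endpoint of the other. Then $\Psi^mc$ has at least $K^m$ essential intersections with the posts, and \ref{P2} applies.

(2) Choose $m$ so that $\Psi^m$ fixes each point of $R'$, with positive eigenvalues. By \ref{P1}, it is enough to show that the points of $R'\setminus R$ can be forgotten one at a time without changing the entropy of the class of $\Psi^m$. So let $R\subset E\subset R\cup R'$ and $z\in E\setminus R$. Conjugating by an iterate of $\phi$, we may assume that $z\in\Lambda$. In a standard form of $(\Psi^m,E)$, the only $(E\setminus\{z\})$-free end is $z$. By Lemma~\ref{lem:forget}, it suffices to show that $z$ is not a one-pronged end of a pseudo-Anosov piece.

Put $z_j=\Psi^jz$ and $E_j=\Psi^jE$. Lift $\Psi$ to maps $\wt\Psi$ between the universal covers of the successive surfaces $M\setminus E_j$. Choose one of the two horizontal rays at $z$, lift it to a ray from a cusp $\wt z_0$, and follow its images, which start at cusps $\wt z_j$. These rays meet no puncture, since the unstable manifold of a periodic point contains no other periodic point.

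The point $z_j$ lies between the two posts of its branch. Let $s_j$ be the lifted post of that branch first met by the $j$th ray, and let $A_j$ be the closed interval at infinity beyond $s_j$. The image of the segment from $\wt z_j$ to $s_j$ ends over a point outside $I\times J_0$, so it crosses $s_{j+1}$ exactly once. Thus $s_{j+1}$ separates $\wt z_{j+1}$ from $\wt\Psi s_j$, and
\[
 \wt\Psi(A_j)\subset\operatorname{int}A_{j+1}.
\]

After $m$ steps the ray returns to itself, up to a deck transformation. Hence the projection of $A_0$ to the circle in \ref{P3} is mapped into itself. The two choices of ray give two such arcs. They are disjoint, because the two posts of the branch are disjoint and each ray reaches its post without crossing either of them. A circle homeomorphism with just one attracting and one repelling fixed point cannot have two disjoint, nondegenerate, forward invariant closed arcs. The conclusion follows from \ref{P3}.
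\end{proof}

\subsection{Horseshoes pinned by a measure}

\begin{proposition}\label{prop:measure}
Let $\mu$ be an ergodic measure of $\phi$ carried by the interior of a cycle of pseudo-Anosov pieces, and let $0<\alpha<h_\mu(\phi)$. There are a finite invariant set $R$ in the interior of this cycle and finitely many open sets of positive $\mu$-measure such that $h(\phi,R)>\alpha$, and
\[
 h(\phi,R_1\cup R)=h(\phi,R_1)
\]
for every finite invariant set $R_1$ that meets all these open sets.
\end{proposition}

\begin{proof}
Take a generating Markov partition of the cycle into flat rectangles, with sides in periodic leaves \cite{FLP}. Since $\mu$ has no atoms, the sides have measure zero. Let $\cB_a^b$ be the $\sigma$-algebra generated by the itinerary between times $a$ and $b$. The atoms of $\cB_0^\infty$ are vertical segments, and those of $\cB_{-\infty}^0$ are horizontal segments. Positive entropy implies that the conditional measures on both are nonatomic. So almost every point has conditional mass above it, below it, to its left and to its right.

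We can therefore find a rectangle $\Pi=I_0\times J_0$, numbers $c,\eta>0$, and a set $E\subset\Pi$ of positive measure, such that each point of $E$ has mass greater than $c$ beyond distance $3\eta$ in each of the four directions. Shrink $E$ so that it lies within distance $\eta$ of one of its points $(x_0,y_0)$. Put
\[
 I=[x_0-2\eta,x_0+2\eta],\qquad J=[y_0-2\eta,y_0+2\eta].
\]
Let $A$ be either component of $\Pi\setminus(I_0\times J)$, and $B$ either component of $\Pi\setminus(I\times J_0)$. Since $\phi^{-n}B$ is $\cB_0^\infty$-measurable, the martingale theorem gives
\begin{align*}
 \mu(A\cap\phi^{-n}B\mid\cB_0^n)
 &=\mu(A\mid\cB_0^n)\,\mu(\phi^{-n}B\mid\cB_0^n)+o(1)\\
 &=\mu(A\mid\cB_0^\infty)\cdot\bigl(\mu(B\mid\cB_{-\infty}^0)\circ\phi^n\bigr)+o(1)
\end{align*}
in $L^1$. The last product exceeds $c^2$ on $E\cap\phi^{-n}E$. This set has measure at least $\mu(E)^2/2$ for infinitely many $n$.

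Fix $\alpha<\alpha'<h_\mu(\phi)$. By the Shannon--McMillan--Breiman theorem, for infinitely many $n$ at least $e^{n\alpha'}$ atoms of $\cB_0^n$ meet $E\cap\phi^{-n}E$ and meet all four sets $A\cap\phi^{-n}B$ in positive measure. These atoms are thin vertical strips of $\Pi$, and their images under $\phi^n$ are thin horizontal strips. Keeping at least a quarter of them, we make the closures disjoint in both families. For large $n$ we obtain a flat horseshoe with $\frac1n\log(K-4)>\alpha$, all of whose corners have positive measure. These corners are the open sets of the statement.

Discard the branches with the leftmost and rightmost $V_i$, and those with the highest and lowest $H_i$. Shrink $I$ and $J$ so that they lie strictly between the corresponding extreme intervals. The remaining branches, at least $K-4$ in number, form a flat horseshoe. It is pinned by the periodic points with itineraries $(a\,i\,b)^\infty$, where $i$ is a remaining branch, $H_a$ is highest or lowest, and $V_b$ is leftmost or rightmost. Let $R$ be the union of their $\phi$-orbits. Apply Lemma~\ref{lem:pinned}(1) to the smaller horseshoe and Lemma~\ref{lem:pinned}(2) to the larger one.
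\end{proof}

\begin{corollary}\label{cor:interior}
Let $S$ be a piece of entropy greater than $\alpha\ge0$. The interior of the cycle of $S$ contains infinitely many pairwise disjoint finite invariant sets $R$ with $h(\phi,R)>\alpha$.
\end{corollary}

\begin{proof}
We may assume $\alpha>0$. Apply Proposition~\ref{prop:measure} to the flat area, whose entropy is that of the piece. Add the resulting set to $P$ and repeat.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lsc}
The function $\hbr$ is lower semicontinuous on the space of all homeomorphisms. Consequently, \eqref{eq:basic} holds.
\end{proposition}

\begin{proof}
Let $h(g,P)>\alpha\ge0$. Since $h(\cdot,\emptyset)$ is locally constant, we may assume $P\ne\emptyset$. Take a standard form $\phi$ of $(g,P)$, a set $R$ from Corollary~\ref{cor:interior}, and the bound $\rho>0$ from Lemma~\ref{lem:persist}(3).

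If $g'$ is close to $g$, there is a small homeomorphism $\zeta$, supported in disjoint disks of radius less than $\rho$ around $P$, such that $\zeta g'$ agrees with $g$ on $P$. The map $\zeta g'$ is isotopic to $g$ relative to $P$. By Lemma~\ref{lem:persist}, it has a finite invariant set $R'$ outside these disks with $h(\zeta g',R')=h(\phi,R)$. Then $R'$ is also $g'$-invariant, and $h(g',R')=h(\phi,R)>\alpha$.

The last assertion follows because $\hbr\le\htop$.
\end{proof}

\section{Controlled representatives}\label{sec:controlled}

\subsection{Smoothing in the necks}\label{subsec:necks}

Apply Lemma~\ref{lem:persist} to the interior cone points and the branch points of a standard form. By \eqref{eq:add}, we may enlarge $P$ without changing $h(g,P)$ so that there are no such points. Polar coordinates at the ends then make each piece a smooth surface with boundary, on which the standard form is smooth. Near the boundary it sends radial lines to radial lines.

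Write each neck as $S^1\times[0,3]$, with $S^1\times\{3\}$ collapsed to the point of $P$ in the case of a disk. These coordinates $(\theta,t)$ continue the polar coordinates of the adjacent pieces, and they define a smooth structure on $M$. The \emph{outer zones} are the annuli of width one adjacent to the pieces. The rest of a neck is its \emph{middle zone}.

A homeomorphism of the union of the necks is \emph{fibered} if it permutes the outer zones preserving the family of radial lines, and permutes the middle zones preserving the family of level circles. On each zone it is a skew product of one-dimensional homeomorphisms. Hence it has zero entropy.

\begin{lemma}\label{lem:necks}
Let $\phi_1$ be a homeomorphism that is fibered on the necks, is a diffeomorphism on the pieces, and preserves radial lines near their boundaries. Then $\phi_1$ is a uniform limit of diffeomorphisms that agree with it on the pieces, are fibered on the necks, and have an iterate equal to the identity near $P$.
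\end{lemma}

\begin{proof}
On an outer zone, $\phi_1(\theta,t)=(b(\theta),r_\theta(t))$ with $b$ smooth. On a middle zone, $\phi_1(\theta,t)=(b_t(\theta),r(t))$. By small modifications that keep these forms, we make the map continue that of the piece smoothly across its boundary, equal $(b(\theta),t)$ near the circles between zones, and equal the identity in coordinates near the centers of the disks. (We reverse the coordinates of an annulus when necessary.) It remains to smooth the families $r_\theta$ and $b_t$ and the map $r$. This is done by convolution and a partition of unity in the parameter, since increasing functions form a convex set.
\end{proof}

Any standard form can be made fibered by an isotopy inside the necks. Thus, after enlarging $P$ as above, there is a $C^\infty$ standard form whose ergodic measures of positive entropy are all carried by the interiors of the pseudo-Anosov pieces. We call it a \emph{smooth standard form}.

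\subsection{Straightening a triangulation}

\begin{proof}[Proof of Theorem~\ref{thm:controlled}]
Enlarge $P$ as in Section~\ref{subsec:necks}, and let $\phi_0$ be a standard form. Subdivide the given triangulation to obtain a triangulation $T$ with vertex set $P$, and put $T'=g(T)$. We will redraw $T$ and $T'$ in the flat geometry, keeping disjoint edges disjoint. We then adjust $\phi_0$ so that it maps the first drawing to the second.

Each lifted edge of $T$ or $T'$ joins two cusps and so determines a geodesic of $\cY$. This geodesic is a finite sequence of \emph{saddle connections}, that is, straight segments between vertices. Lifts of $\phi_0$ carry the geodesics of $T$ to those of $T'$.

Different geodesics may share a saddle connection, and we must separate them. Orient each saddle connection $\sigma$ that occurs in $M$, and fix a lift of it. Given two geodesics through this lift, follow them forward to the last vertex they share. The boundary of the corresponding lifted neck, including the cusp in the case of a disk, is cyclically ordered. The geodesics enter it at the same point. We regard a geodesic that ends there as leaving through the cusp. Unless both end there, they leave through different points, and one of them is to the left of the other. This defines a total preorder. Following the geodesics backward gives a second one, with left still measured using the orientation of $\sigma$.

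Order the geodesics through $\sigma$ by the first preorder, break ties with the second, and break any remaining ties arbitrarily. Replace $\sigma$ by disjoint smooth \emph{strands} in this order. We take them radial near their ends and as $C^1$-close to $\sigma$ as will be needed.

In each neck, join consecutive strands by a \emph{chord} in the homotopy class prescribed by the lifted edge. If the lifted chord has endpoints $\theta_1<\theta_2$ on the same boundary line, draw it as the tent
\[
 t=\kappa\min(\theta-\theta_1,\theta_2-\theta),
\]
where $t$ is measured from that line and $\kappa$ is one small constant that keeps all tents in the outer zones. Draw a chord crossing an annulus radially in the outer zones and straight in the middle zone. Draw a chord ending at a point of $P$ radially. Two lifted chords with unlinked endpoints are then disjoint. Let $e^*$ be the arc so obtained from an edge $e$. It is homotopic to $e$ in $M\setminus P$.

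\begin{claim}\label{claim:disjoint}
The arcs $e^*$, $e\in T$, are simple and have disjoint interiors, and the same holds for $T'$. If $e\in T$ and $e'\in T'$ are disjoint, then so are $e^*$ and $e'^*$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:disjoint}]
Each lift of $e^*$ is an embedded line, because a geodesic visits a vertex at most once. It suffices to consider two lifted edges whose pairs of endpoints are different and unlinked at infinity, and to show that their new representatives are disjoint. Recall that their geodesics have connected intersection. Also, two lines with four distinct endpoints that cross exactly once are linked.

If the geodesics are disjoint, so are the representatives. They cannot meet only at an interior point of a piece, since they would cross there and be linked. If they meet only at a vertex, their chords there are unlinked for the same reason.

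Suppose finally that they share a sequence of saddle connections. If the forward and backward comparisons were strictly opposite, then parallel strands along the shared part would give two lines crossing exactly once. So the comparisons agree, or exactly one is a tie. Our rule therefore puts one line on the same side of the other along every shared saddle connection, however these were oriented. It is the side prescribed at the extremities of the shared part. The chords are consequently unlinked at every common vertex.
\end{proof}

In particular, the saddle connections used by $T'$ are simple and pairwise disjoint.

\begin{claim}\label{claim:model}
There is a homeomorphism $\phi_1$ isotopic to $g$ relative to $P$, satisfying the hypotheses of Lemma~\ref{lem:necks}, with $\phi_1(e^*)=(ge)^*$ for all $e\in T$. Its smoothings have entropy at most $h(g,P)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:model}]
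We first choose a $\phi_0$-invariant foliation $\cF$, transverse to the saddle connections in use and tangent to the boundary near their endpoints. In the pseudo-Anosov pieces take the vertical foliation. There are no vertical saddle connections, and near the endpoint of any other saddle connection the leaves are the regular level sets of $r\cos\theta$.

In the periodic pieces, the iterates of the saddle connections form a finite graph. The finite group generated by $\phi_0$ on each cycle acts freely. On the quotient, choose a line field near this graph, transverse to each saddle connection and tangent to the boundary. Its lift foliates a thin invariant neighborhood of the graph by short arcs.

Around the saddle connections $\sigma$ used by $T'$, take disjoint thin rectangles with coordinates $(u,v)$. We require that the leaves of $\cF$ be the lines $u=\text{const}$, and that the lines $v=\text{const}$ be radial near the two ends. The $T'$-strands along $\sigma$ are disjoint graphs over $u$, constant near the ends. So are the $\phi_0$-images of the $T$-strands along $\phi_0^{-1}\sigma$. The two families have the same order, because lifts of $\phi_0$ preserve left and right.

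There is therefore a diffeomorphism $\chi(u,v)=(u,\chi_u(v))$, supported in the rectangles, that carries the second family to the first, with $\chi_u$ independent of $u$ near the ends. Set $\phi_1=\chi\circ\phi_0$ on the pieces. It preserves radial lines near the boundary. Its lifts send the endpoints of the chords of $T$ to those of the corresponding chords of $T'$.

We extend $\phi_1$ to the necks in the isotopy class of $\phi_0$. On an outer zone with boundary map $b$, set $\phi_1(\theta,t)=(b(\theta),r_\theta(t))$. Here $r_\theta$ is the piecewise linear homeomorphism sending the heights of the $T$-tents over $\theta$ to the heights of the corresponding $T'$-tents over $b(\theta)$. Both lists of heights are ordered by inclusion of the bases, so this is well defined. On a middle zone, map each level circle so that the points of the crossing chords correspond. The lifted circle maps with this property form a nonempty convex set, and they can be chosen continuously with the given boundary values. Now $\phi_1(e^*)=(ge)^*$.

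Let $\phi_2$ be a smoothing from Lemma~\ref{lem:necks}, and let $\mu$ be an ergodic measure of $\phi_2$ with positive entropy. It is not carried by the necks. On the periodic pieces, an iterate of $\phi_2$ preserves each of the short leaves of $\cF$ and is the identity outside their union, so the entropy there is zero.

Hence $\mu$ is carried by the interior of a cycle of pseudo-Anosov pieces. There $\phi_2^*dx=\pm\lambda\,dx$, since $\chi$ moves points vertically. By recurrence to a compact part of the interior, $\log\lambda$ is a Lyapunov exponent of $\mu$. Ruelle's inequality \cite{Rue} for $\phi_2^{-1}$ shows that the other exponent is negative. The same inequality for $\phi_2$ gives $h_\mu(\phi_2)\le\log\lambda\le h(g,P)$.
\end{proof}

By Claim~\ref{claim:disjoint} and the isotopy theorem for systems of disjoint arcs \cite[Chapters~1--2]{FM}, there is a homeomorphism $\pi$, isotopic to the identity relative to $P$, with $\pi(e^*)=e$ for all $e\in T$. Put $\psi=\pi\phi_1\pi^{-1}$.

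Let $\Delta,\Delta'$ be closed triangles of $T$ with $g(\Delta)\cap\Delta'=\emptyset$. By the two claims, $\psi(\Delta)$ and $\Delta'$ have disjoint boundaries. Each contains no point of $P$ other than its own vertices, so they are disjoint. It follows that for $x\in\Delta$ the point $\psi(x)$ lies in a triangle meeting $g(\Delta)$. Thus $d(\psi,g)<2\epsilon$.

Finally, replace $\phi_1$ by a close smoothing $\phi_2$. Replace $\pi$ by a close diffeomorphism $\pi'$ fixing $P$, from the auxiliary smooth structure to the given one. Then $\phi=\pi'\phi_2\pi'^{-1}$ is $2\epsilon$-close to $g$ and has entropy at most $h(g,P)$. Equality holds because $\phi$ is isotopic to $g$ relative to $P$.
\end{proof}

\section{Intermediate values}\label{sec:ivt}

\begin{proof}[Proof of Theorem~\ref{thm:ivt}]
If $M$ is the sphere and $Q$ is empty, replace $Q$ by a fixed point; this does not change $h(g,Q)$. Fix $\alpha$ with $h(g,Q)<\alpha<\hbr(g)$, and choose $P\supset Q$ with $h(g,P)>\alpha$. After enlarging $P$, let $\phi$ be a smooth standard form of $(g,P)$. We will find values of $h(g,\cdot)$ arbitrarily close to $\alpha$.

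\begin{claim}\label{claim:measure}
Let $R_1$ be a finite $\phi$-invariant set with $h(\phi,R_1)>0$. There is an invariant measure $\nu$ with $h_\nu(\phi)\ge h(\phi,R_1)$ and the following property. Given finitely many open sets of positive $\nu$-measure, some finite invariant set $R_2\supset R_1$ meets them all and satisfies $h(\phi,R_2)=h(\phi,R_1)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:measure}]
Let $\psi$ be a standard form of $(\phi,R_1)$. Apply Lemma~\ref{lem:persist} to the fixed points of $\psi^n$ in the interiors of its pseudo-Anosov pieces. We obtain $\phi$-invariant sets $F_n\subset\operatorname{Fix}(\phi^n)$ with
\[
 h(\phi,R_1\cup F_n)=h(\phi,R_1)=\limsup_n\tfrac1n\log\#F_n .
\]
Their points are pairwise Nielsen inequivalent in $M\setminus R_1$.

Since $\phi$ is smooth, it extends to the compact surface obtained by blowing up $R_1$ into circles. On that surface the sets $F_n$ are $(n,\delta)$-separated for a fixed $\delta>0$. By the usual proof of the variational principle \cite[Theorem~8.6]{Wal}, some weak limit of the uniform measures on the $F_n$ has entropy at least $h(\phi,R_1)$. The boundary circles carry no entropy, so the projection $\nu$ of this limit to $M$ has the same entropy. Take $R_2=R_1\cup F_n$ for large $n$ in the chosen subsequence.
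\end{proof}

\begin{claim}\label{claim:uniform}
Let $R_k\supset Q$ be finite $\phi$-invariant sets with $\inf_kh(\phi,R_k)>\alpha$. There is a finite invariant set $R$ of rigid points of $\phi$ such that
\[
 \alpha<h(\phi,Q\cup R)\le h(\phi,R_k)
\]
for infinitely many $k$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:uniform}]
Let $\nu_k$ be the measure given by Claim~\ref{claim:measure} for $R_k$, and pass to a subsequence with $\nu_k\to\nu$. Metric entropy is upper semicontinuous for a $C^\infty$ diffeomorphism \cite{New}, so $h_\nu(\phi)>\alpha$. Choose an ergodic component $\mu$ with $h_\mu(\phi)>\alpha$ and $\operatorname{supp}\mu\subset\operatorname{supp}\nu$. It is carried by the interiors of the pseudo-Anosov pieces.

Proposition~\ref{prop:measure} gives a set $R$ with $h(\phi,R)>\alpha$ and finitely many open sets of positive $\mu$-measure. For large $k$ these sets have positive $\nu_k$-measure. They are therefore all met by a finite invariant set $R_k'\supset R_k$ with $h(\phi,R_k')=h(\phi,R_k)$. Hence
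\[
 \alpha<h(\phi,Q\cup R)\le h(\phi,R_k'\cup R)=h(\phi,R_k')=h(\phi,R_k).\qedhere
\]
\end{proof}

Let $\beta$ be the infimum of the numbers $h(\phi,R_1)$ that exceed $\alpha$, where $R_1\supset Q$ is finite and $\phi$-invariant.

\begin{claim}\label{claim:nogap}
One has $\beta=\alpha$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:nogap}]
Suppose that $\beta>\alpha$. Claim~\ref{claim:uniform}, applied to a minimizing sequence, shows that $\beta=h(\phi,P_1)$ for some $P_1\supset Q$. Let $\psi$ be a standard form of $(\phi,P_1)$, and call its pieces of entropy $\beta$ \emph{top pieces}. Since $h(\phi,Q)<\beta$, Lemma~\ref{lem:forget} shows that every top piece has a $Q$-free one-pronged end.

Consider the disks of all the $Q$-free ends of top pieces. Any two of them are nested or disjoint, since otherwise they would cover $M$, which would be a sphere with $Q=\emptyset$. Take a maximal disk, and let $S$ be the top piece to which it is attached. By maximality, $S$ lies in none of the disks. The family of disks is invariant, so the same holds for the whole cycle of $S$.

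By Corollary~\ref{cor:interior}, the interior of this cycle contains a finite $\psi$-invariant set $R'$ with $h(\psi,R')>\alpha$. It misses all the disks. Thus, in the standard form relative to $P_1\cup R'$, every top piece has a $(Q\cup R')$-free one-pronged end. Lemma~\ref{lem:forget} gives
\[
 \alpha<h(\psi,Q\cup R')<\beta .
\]
By Lemma~\ref{lem:persist}, the middle number is $h(\phi,R_1)$ for some finite $\phi$-invariant $R_1\supset Q$. This contradicts the definition of $\beta$.
\end{proof}

Given $\epsilon>0$, choose $R_1\supset Q$ with $\alpha<h(\phi,R_1)<\alpha+\epsilon$. Claim~\ref{claim:uniform}, applied to a constant sequence, gives a set $R$ of rigid points with $\alpha<h(\phi,Q\cup R)<\alpha+\epsilon$. Lemma~\ref{lem:persist} transfers $Q\cup R$ to $g$, with the same entropy.
\end{proof}

\section{Entropy formula}\label{sec:formula}

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
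Put $a=\hbr(g)$. Let $Q_0$ be a finite $g$-invariant set meeting every $A_j$ that contains a periodic point. Call the other $A_j$ \emph{aperiodic}. We first arrange that the perturbations needed for these sets take place in disjoint invariant regions.

The \emph{type} of a point is the set of indices $j$ such that its full orbit meets $A_j$. Near a given point the type can only increase. In each aperiodic $A_j$ choose a point whose type is maximal among the points of $A_j$; the type is then constant near it. Keep one chosen point for each type that occurs, and call these points $x_1,\dots,x_r$. The index of every aperiodic set belongs to one of their types.

The points $x_i$ are not periodic. We can therefore choose $N$ and small open disks $D_i\ni x_i$ such that:
\begin{itemize}
\item $D_i$ contains no periodic point, the type is constant on $D_i$, and $\operatorname{diam}g(D_i)<\epsilon$;
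\item the disks $g^kD_i$, $|k|\le N$, are pairwise disjoint, and each $A_j$ in the type of $x_i$ contains one of them.
\end{itemize}
The invariant open sets $U_i=\bigcup_{k\in\mathbb Z}g^kD_i$ are pairwise disjoint, because their types differ. They contain no periodic point of $g$.

Since $g$ is nonwandering, there is a least $n\ge1$ with $g^nD_i\cap D_i\ne\emptyset$. In particular $U_i$ has finitely many components. Choose $y\in D_i$ with $g^ny\in D_i$, and a homeomorphism $\zeta_i$ compactly supported in $D_i$ with $\zeta_i(g^ny)=y$. Set
\[
 G_i=g\circ\zeta_i,\qquad G=g\circ\zeta_1\circ\dots\circ\zeta_r .
\]
Then $d(G,g)<\epsilon$, the map $G$ preserves $U_i$ and agrees there with $G_i$, and $G_i$ has a periodic orbit in $U_i$. Every $G$-orbit in $U_i$ meets $D_i$, since otherwise it would be a $g$-orbit in $U_i$ avoiding $D_i$. As $G^kD_i=g^kD_i$ for $|k|\le N$, it also meets every $A_j$ in the type of $x_i$.

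A finite $G$-invariant set $R$ that misses all the $U_i$ is $g$-invariant, and $G$ is isotopic to $g$ relative to it. The same reasoning applies to $G_i$. Thus
\begin{equation}\label{eq:meets}
 h(G,R)>a\ \Longrightarrow\ R\cap\textstyle\bigcup_iU_i\ne\emptyset,
 \qquad
 h(G_i,R)>a\ \Longrightarrow\ R\cap U_i\ne\emptyset .
\end{equation}

\begin{claim}\label{claim:holes}
There is a finite $g$-invariant set $Q\supset Q_0$ with the following property. If a closed disk has its boundary in $U_i$ and meets $U_j$, where $j\ne i$, then it meets $Q$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:holes}]
For a component $W$ of $U_i$ and a component $W'$ of $U_j$, let $K$ be the component of $M\setminus W$ containing $W'$. There are finitely many such continua. Each is invariant under an iterate of $g$ and has connected complement.

A disk with boundary in $W$ that meets $W'$ contains $K$ in its interior. In that case $K$ is a nonseparating plane continuum, so it contains a periodic point of $g$ by the Cartwright--Littlewood theorem \cite{CL}. Add to $Q_0$ one periodic orbit for each $K$ of this kind.
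\end{proof}

\begin{claim}\label{claim:one}
For each $i$ there is a nonempty finite $G_i$-invariant set $O_i\subset U_i$ with $h(G_i,Q\cup O_i)\le a+\epsilon$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:one}]
If $\hbr(G_i)\le a+\epsilon$, take any periodic orbit in $U_i$. Otherwise note that $h(G_i,Q)=h(g,Q)\le a$. Theorem~\ref{thm:ivt} gives a finite $G_i$-invariant set $R\supset Q$ with $a<h(G_i,R)<a+\epsilon$. By \eqref{eq:meets}, the set $O_i=R\cap U_i$ is nonempty, and it has the required property.
\end{proof}

The set $P=Q\cup O_1\cup\dots\cup O_r$ is $G$-invariant and meets every $A_j$. It remains to show that the different sets $O_i$ do not create entropy together.

\begin{claim}\label{claim:union}
Every piece $S$ of a standard form of $(G,P)$ has entropy at most $a+\epsilon$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:union}]
Suppose that $S$ has entropy $\log\lambda>a$. We first show that the curves of some piece in its cycle can be isotoped into a single $U_i$.

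By Corollary~\ref{cor:interior} and Lemma~\ref{lem:persist}, we can enlarge $P$ to a set $\widehat P$ by adding any number of disjoint $G$-invariant sets $R$ with $h(G,R)>a$. Their points become new ends of the pieces in the cycle of $S$. Each of these sets meets $\bigcup_iU_i$, by \eqref{eq:meets}. If we add enough of them, two new points $z,z'$ are ends of the same piece and lie in the same component $W$ of some $U_i$. We may assume that this piece is $S$.

Let $c\subset W\setminus\widehat P$ bound a thin disk in $W$ containing $z$, $z'$ and no other point of $\widehat P$. The curve $c$ cannot be isotoped off $S$ in $M\setminus\widehat P$, because a twice-punctured disk contains no pseudo-Anosov piece. Choose a multiple $k$ of the period of $S$ with $G^kW=W$. For $n$ large, take a compact connected subsurface $\Sigma\subset W\setminus\widehat P$ containing $c$ and $G^{kn}c$ in its interior.

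By \ref{P4}, the boundary of $\Sigma$ can be isotoped off $S$. Since $\Sigma$ contains $c$, the piece $S$ can be isotoped into the union of $\Sigma$ with its complementary disks and once-punctured disks. Hence every simple closed curve of $S$ can be isotoped into $\Sigma$. Apply this to a curve that was already essential and nonperipheral in $S$ relative to $P$. By \ref{P2}, we obtain a simple closed curve $\gamma\subset W\setminus P$ with
\begin{equation}\label{eq:growth}
 \tfrac1{kn}\log i_P(G^{kn}\gamma,\gamma)\longrightarrow\log\lambda .
\end{equation}

Fix $n$, and let $\Sigma'\subset W\setminus P$ be a compact connected subsurface containing $\gamma$ and $G^{kn}\gamma=G_i^{kn}\gamma$. By Claim~\ref{claim:holes}, a complementary disk of $\Sigma'$ misses $P$ if and only if it misses $Q\cup O_i$. Attaching all such disks to $\Sigma'$ gives a surface that is incompressible both in $M\setminus P$ and in $M\setminus(Q\cup O_i)$. Both intersection numbers can be computed in this surface, so
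\[
 i_P(G^{kn}\gamma,\gamma)=i_{Q\cup O_i}(G_i^{kn}\gamma,\gamma).
\]
Now \eqref{eq:growth}, \ref{P2} and Claim~\ref{claim:one} give $\log\lambda\le h(G_i,Q\cup O_i)\le a+\epsilon$.
\end{proof}

By \ref{P1}, we conclude that $h(G,P)\le a+\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In view of \eqref{eq:basic}, it suffices to prove the second assertion. Fix $t>\hbr(g)$ and $\epsilon>0$. Choose a triangulation whose triangles, and their $g$-images, have diameter less than $\epsilon$. Take disjoint small disks $A_1,\dots,A_m$ around its vertices.

Any choice of one point in each $A_j$ is the vertex set of a triangulation, obtained from the first by a homeomorphism supported in these disks. If the disks are small enough, the new triangles and their images under any map sufficiently close to $g$ still have diameter less than $\epsilon$.

Theorem~\ref{thm:closing} gives such a map $G$, with $d(G,g)<\epsilon$, and a finite $G$-invariant set $P$ meeting all the $A_j$, with $h(G,P)<t$. Theorem~\ref{thm:controlled} gives a $C^\infty$ diffeomorphism $\phi$ with
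\[
 d(\phi,g)<3\epsilon,\qquad \htop(\phi)=h(G,P)<t .
\]

By construction, a point of $P$, of period $p$, has an arbitrarily small disk neighborhood $D$ on which $\phi^p$ is the identity. Entropy is continuous on $C^\infty$ surface diffeomorphisms \cite{Kat,New}. Along an isotopy from the identity to a map with a large horseshoe, we therefore find a diffeomorphism $\zeta$ compactly supported in $D$ with $\htop(\zeta)=pt$. Then $\phi\circ\zeta$ has entropy $t$, and it is $3\epsilon$-close to $g$ if $D$ is small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Under the hypothesis of (1), Theorem~\ref{thm:main} gives $\hbr(g)\ge t$. By Lemma~\ref{lem:persist}, or by classical Nielsen theory when $P$ is empty, the growth rate of $\#\operatorname{Fix}(g^n)$ is at least $h(g,P)$ whenever this number is positive. This proves (1).

Lower semicontinuity at $g$ means that $\hrob(g)=\htop(g)$, which gives (2). For (3), if $\hbr(g)$ is finite, apply Theorem~\ref{thm:main} to numbers $t_j>\hbr(g)$ tending to $\htop(g)$. If it is infinite, any smooth approximations will do, by \eqref{eq:basic}.
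\end{proof}

\section{Questions}\label{sec:questions}

\begin{question}[Wandering points]
Does $\hrob(g)=\hbr(g)$ hold for every surface homeomorphism?
\end{question}

Closing a wandering orbit may require a perturbation near its limit sets. The new periodic orbits need not return to the wandering region, so the argument of Claim~\ref{claim:one} no longer locates them.

\begin{question}[Conservative approximation]
If $g$ preserves area, can the diffeomorphisms in Theorem~\ref{thm:main} be chosen to preserve area?
\end{question}

\begin{question}[The endpoint]
If $g$ is nonwandering and $\hbr(g)$ is finite, does the second assertion of Theorem~\ref{thm:main} hold for $t=\hbr(g)$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AM} M.~R.~R. Alves and M. Meiwes, \emph{Braid stability and the Hofer metric}, arXiv:2112.11351.

\bibitem{AMS} M.~R.~R. Alves, M. Meiwes, and B. Sohn, \emph{Robustness of topological entropy under small area deformations}, arXiv:2608.31132.

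\bibitem{AF} D. Asimov and J. Franks, \emph{Unremovable closed orbits}, Geometric dynamics, Lecture Notes in Math. 1007, Springer, 1983, 22--29.

\bibitem{BCL} F. B\'eguin, S. Crovisier, and F. Le Roux, \emph{Construction of curious minimal uniquely ergodic homeomorphisms on manifolds: the Denjoy--Rees technique}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007), 251--308.

\bibitem{Boy94} P. Boyland, \emph{Topological methods in surface dynamics}, Topology Appl. \textbf{58} (1994), 223--298.

\bibitem{Boy99} P. Boyland, \emph{Isotopy stability of dynamics on surfaces}, Contemp. Math. \textbf{246} (1999), 17--45.

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CRRU} P.~D. Carrasco, F. Rodriguez-Hertz, J. Rodriguez-Hertz, and R. Ures, \emph{Entropy and periodic points in pseudo-Anosov isotopy classes}, arXiv:2610.26230.

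\bibitem{CL} M.~L. Cartwright and J.~E. Littlewood, \emph{Some fixed point theorems}, Ann. of Math. \textbf{54} (1951), 1--37.

\bibitem{dCH} A. de Carvalho and T. Hall, \emph{Pruning theory and Thurston's classification of surface homeomorphisms}, J. Eur. Math. Soc. \textbf{3} (2001), 287--333.

\bibitem{CB} A. Casson and S. Bleiler, \emph{Automorphisms of surfaces after Nielsen and Thurston}, Cambridge University Press, 1988.

\bibitem{Col} P. Collins, \emph{Entropy-minimising models of surface diffeomorphisms relative to homoclinic and heteroclinic orbits}, arXiv:math/0311187.

\bibitem{EP} D.~B.~A. Epstein and R.~C. Penner, \emph{Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. \textbf{27} (1988), 67--80.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FLP} A. Fathi, F. Laudenbach, and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

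\bibitem{FH} J. Franks and M. Handel, \emph{Entropy and exponential growth of $\pi_1$ in dimension two}, Proc. Amer. Math. Soc. \textbf{102} (1988), 753--760.

\bibitem{GT} A. Garc\'ia-Sassi and F. Tal, \emph{Essential factors for surface homeomorphisms}, arXiv:2610.16743.

\bibitem{Hal91} T. Hall, \emph{Unremovable periodic orbits of homeomorphisms}, Math. Proc. Cambridge Philos. Soc. \textbf{110} (1991), 523--531.

\bibitem{Hal94} T. Hall, \emph{The creation of horseshoes}, Nonlinearity \textbf{7} (1994), 861--924.

\bibitem{Hut} M. Hutchings, \emph{Braid stability for periodic orbits of area-preserving surface diffeomorphisms}, arXiv:2303.07133.

\bibitem{Jia} B. Jiang, \emph{Estimation of the number of periodic orbits}, Pacific J. Math. \textbf{172} (1996), 151--185.

\bibitem{Kat} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980), 137--173.

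\bibitem{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999), 103--149.

\bibitem{Mei} M. Meiwes, \emph{Topological entropy and orbit growth in link complements}, arXiv:2308.06047.

\bibitem{New} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. \textbf{129} (1989), 215--235.

\bibitem{Nit} Z. Nitecki, \emph{On semi-stability for diffeomorphisms}, Invent. Math. \textbf{14} (1971), 83--122.

\bibitem{Ree} M. Rees, \emph{A minimal positive entropy homeomorphism of the $2$-torus}, J. London Math. Soc. \textbf{23} (1981), 537--550.

\bibitem{Rue} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. \textbf{9} (1978), 83--87.

\bibitem{Thu} W. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. \textbf{19} (1988), 417--431.

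\bibitem{Wal} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.

\end{thebibliography}

\end{document}
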